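\documentclass[11pt]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\title{Absolutely continuous part of the limiting spectral distribution of preferential attachment trees and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency eigenvalues of preferential attachment trees with bounded additive fitness and of random recursive trees. For the linear preferential attachment tree and the random recursive tree, Bhamidi, Evans and Sen proved that the limiting spectral distribution has a dense set of atoms, and asked whether it is purely discrete. We show that it is not: it has an absolutely continuous part, whose density is positive almost everywhere on the real line. We obtain the same conclusion for affine preferential attachment graphs with any number of edges per vertex, including the Barab\'asi--Albert graph. The proofs rest on the description of the weak local limit by mixed Poisson point processes.
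\end{abstract}

\section{Introduction}

The spectra of preferential attachment graphs have been studied since shortly after Barab\'asi and Albert \cite{BA} proposed these graphs as models of real networks. Simulations showed early on that the eigenvalues do not follow the semicircle law \cite{FDBV}. Their empirical distribution does converge, but no formula for the limit is known.

Bhamidi, Evans and Sen \cite{BES} proved this convergence for several random trees, among them the linear preferential attachment tree and the random recursive tree, and showed that the atoms of the limit are dense in $\R$. They asked whether the limit also has a continuous component \cite[Remark 4.3]{BES}. The general criterion of Bordenave, Sen and Vir\'ag \cite{BSV} does not apply, because the local limits of these trees have only one end. In this paper we answer the question for both trees, and we show that the continuous component contains an absolutely continuous one. Our starting point is the description of the weak local limit that Berger, Borgs, Chayes and Saberi \cite{BBCS} and Lo \cite{Lo} derived from the P\'olya urn representation.

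We consider three sequences $(G_n)$ of random graphs with vertex set $\{1,\dots,n\}$.

\medskip\noindent\textbf{The preferential attachment tree.} Let $\pi$ be a distribution on $(0,\kappa]$ with $\kappa<\infty$. Let $X_1>-1$ be fixed and let $X_2,X_3,\dots$ be i.i.d.\ with law $\pi$. Vertex $2$ sends an edge to vertex $1$. Vertex $n\ge3$ sends an edge to $k<n$ with probability proportional to $X_k$ plus the current in-degree of $k$. The trees of \cite{BES} correspond to constant fitness.

\medskip\noindent\textbf{The random recursive tree.} Vertex $n\ge 2$ sends an edge to a uniformly chosen earlier vertex.

\medskip\noindent\textbf{The preferential attachment graph.} Let $m\ge2$ and $\delta>-m$. Vertices $1$ and $2$ are joined by $m$ edges. Vertex $n\ge3$ sends $m$ edges, one at a time, each to an earlier vertex chosen with probability proportional to its current degree plus $\delta$.

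\subsection{Weak local limit and limiting spectrum}

The three weak local limits have a common form.

\begin{defn}[P\'olya point tree]\label{ppt}
Fix $m\ge1$, $\gamma>0$, $\beta\in\{0,1\}$ and a law $\varpi$ on $(0,\infty)$ with finite mean. Each vertex of the rooted tree $(\cT,o)$ has a \emph{lifetime} and a \emph{strength}, and each vertex other than $o$ has type L or R. The lifetime of $o$ is exponential with rate $\gamma+\beta$. Strengths are drawn independently, from $\varpi$ for the root and for type R, and from the size-biased version of $\varpi$ for type L. A vertex with lifetime $t$ and strength $Z$ has the following children, independently of everything generated before.
\begin{enumerate}
\item Type R children, whose lifetimes form a Poisson process on $(0,t)$ with intensity $Ze^{\beta(t-s)}\,ds$.
\item Type L children, $m-1$ of them if the vertex has type R and $m$ otherwise. Their lifetimes exceed $t$ by independent exponential variables with rate $\gamma$.
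\end{enumerate}
\end{defn}

When rooted at a uniform vertex, $G_n$ converges in distribution in the local topology to $(\cT,o)$, with the following parameters.
\begin{center}
\begin{tabular}{|l|c|c|c|c|l|}
\hline
Model & $m$ & $\beta$ & $\gamma$ & $\varpi$ & Reference\\ \hline
Pref.\ attachment tree & $1$ & $1$ & $\E X_2$ & Gamma$(X_2,1)$ & \cite{Lo}\\
Random recursive tree & $1$ & $0$ & $1$ & point mass at $1$ & \cite[Section 3]{BES}\\
Pref.\ attachment graph & $m$ & $1$ & $1+\delta/m$ & Gamma$(m+\delta,1)$ & \cite{BBCS}, \cite[Chapter 5]{vdH}\\ \hline
\end{tabular}
\end{center}
The age $a\in(0,1]$ of \cite{Lo} corresponds to the lifetime $t=-\gamma^{-1}\log a$. In the first arXiv version of \cite{Lo}, the fitness of a type L vertex is not size-biased. This does not affect us: for trees, we only use that the type L strengths are i.i.d.\ with $\E|\log Z|<\infty$.

Let $\mu_n$ be the empirical distribution of the eigenvalues of the adjacency matrix of $G_n$. The tree $\cT$ is unimodular, so its adjacency operator $A$ is almost surely essentially self-adjoint on finitely supported vectors \cite[Section 2]{Bor}. Let $\sigma$ be its spectral measure at $o$. By \cite{BSV},
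\[
\E\mu_n\longrightarrow\mu:=\E\sigma\quad\text{weakly}.
\]
(Multiple edges meet $o(n)$ vertices on average and can be ignored.) For the trees of \cite{BES}, $\mu_n\to\mu$ in probability. We call $\mu$ the \emph{limiting spectral distribution}.

\subsection{Statement of results}

\begin{thm}\label{trees}
For the preferential attachment tree with any fitness distribution on $(0,\kappa]$, and for the random recursive tree, the absolutely continuous part of $\mu$ has a density that is positive Lebesgue almost everywhere on $\R$. In particular, $\mu$ is not purely discrete.
\end{thm}

\begin{thm}\label{graphs}
The same conclusion holds for the preferential attachment graph, for every $m\ge2$ and $\delta>-m$.
\end{thm}

\begin{remark}
For the linear preferential attachment tree and the random recursive tree, Theorem \ref{trees} and \cite{BES} show that every open interval carries both atoms and absolutely continuous mass of $\mu$. We do not decide whether $\mu$ also has a singular continuous part, and we do not treat the uniform and binary trees of \cite{BES}. The theorems concern $\E\sigma$; they do not assert that $\sigma$ itself has an absolutely continuous part.
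\end{remark}

\subsection{Idea of proof of Theorem \ref{trees}}

When $m=1$, the root and the type L vertices form a ray $v_0=o,v_1,v_2,\dots$, to which finite trees are attached. At a real energy $\lambda$, the inverse of the Green function at $o$ is formally a continued fraction,
\[
Y_k=B_k-1/Y_{k+1},\qquad k\ge0,
\]
where $B_k$ depends on the finite trees at $v_k$. The density of $\mu$ at $\lambda$ is bounded below by the density of $Y_0$ at zero, in a sense made precise in Lemma \ref{approx}. The difficulty is that every $B_k$ is a discrete random variable.

Given the lifetimes and strengths along the ray, the Poisson structure makes the $B_k$ independent compound Poisson variables with more and more jumps. For almost every $\lambda$ the jumps are far from any lattice, so the characteristic function of $B_k$ is very small on a long range of frequencies. We cut the ray at $v_N$, start from a smooth density there, and move towards the root. Each inversion $y\mapsto1/y$ makes the density rougher by a polynomial factor, and adding $B_k$ repairs this at a summable cost in mass. The resulting lower bound is uniform in $N$.

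\subsection{Related works}

The closest results are those of \cite{BES} and \cite{BSV}. The latter gives a continuous part for every unimodular tree with at least two ends. This covers $m\ge2$, but the method bounds the mass of the atoms and does not give absolute continuity. The atoms of unimodular trees are described by Salez \cite{Salez}. Keller \cite{Keller} and Arras and Bordenave \cite{AB} proved that certain Galton--Watson trees have absolutely continuous spectrum, when they are close to a deterministic tree or have offspring of small relative variance. For preferential attachment graphs, Montealegre and Vu \cite{MV} study the moments of the bulk spectrum, and Kharouf \cite{Kha} proves convergence of the spectrum of the normalised Laplacian. We know of no earlier proof of a continuous part for either tree in Theorem \ref{trees}, or of an absolutely continuous part for any of the three models.

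Several of our tools are borrowed. Approximating a spectral measure by averaging over a boundary condition goes back to Carmona \cite{Car}. Diophantine bounds on characteristic functions appear in \cite{AP,Bob}, and Imbrie \cite{Imb} used the combined effect of many discrete variables as a substitute for a smooth potential. Lemma \ref{tail} is a crude form of the relation between singular mass and the tails of boundary values \cite{Pol}. Turning slow Fourier decay into a density by branching is familiar from the smoothing transform \cite{Liu}. Our two substantial external inputs are the theorem of Kleinbock and Margulis \cite{KM} and, for Theorem \ref{graphs} only, the Fourier decay theorem of Li \cite{Li}, which builds on \cite{BD}.

\subsection{Organisation of the paper}

In Section \ref{sapprox} we approximate $\mu$ using finite trees, and in Section \ref{spot} we study the variables $B_k$. Theorems \ref{trees} and \ref{graphs} are proved in Sections \ref{stree} and \ref{sgraph}. The proofs of four auxiliary lemmas are deferred to Section \ref{ssup}. Throughout, $c$ and $C$ are positive constants that may change from line to line.

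\section{Approximation of the spectral measure}\label{sapprox}

Let $F(z)=\int(z-x)^{-1}\rho(dx)$, $\im z>0$, be the Stieltjes transform of a finite, non-zero, positive measure $\rho$. We recall that for almost every real $\lambda$ the limit $F(\lambda):=F(\lambda+i0)$ exists and is finite and non-zero, and that $-\pi^{-1}\im F(\lambda)$ is the density of the absolutely continuous part of $\rho$. There is also a universal constant $C_0$ such that \cite{Loomis}
\begin{equation}\label{weak}
\mathrm{Leb}\{\lambda:|F(\lambda)|>y\}\le C_0\,\rho(\R)/y,\qquad y>0.
\end{equation}

For $v\in\cT$, let $\Gamma_v$ be the Stieltjes transform of the spectral measure at $v$ of the subtree formed by $v$ and its descendants. Deleting an edge is a bounded perturbation, so these subtrees also have essentially self-adjoint adjacency operators. The Schur complement formula gives
\begin{equation}\label{rec}
\Gamma_v(z)=\Big(z-\sum_{w\text{ child of }v}\Gamma_w(z)\Big)^{-1}.
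\end{equation}

From here to the end of Section \ref{stree}, we take $m=1$. Let $v_0=o$, let $v_{k+1}$ be the type L child of $v_k$, and write $t_k$ and $Z_k$ for the lifetime and strength of $v_k$. Let $\cS$ be the $\sigma$-algebra generated by $(t_k,Z_k)_{k\ge0}$. Denote by $\cF_s$ the subtree of a type R vertex with lifetime $s$. It is almost surely finite, since its $j$th generation has mean size at most $(se^s\int z\,d\varpi)^j/j!$. Define
\[
V_k(z):=\sum_{w\text{ type R child of }v_k}\Gamma_w(z),\qquad B_k:=\lambda-V_k(\lambda).
\]
We always take $\lambda$ transcendental, so that the Green function of any finite tree at its root is finite and non-zero at $\lambda$. Given $\cS$, the $B_k$ are independent discrete real variables.

For any sequence $(B_k)$ of independent real variables and any $N\ge1$, put
\[
\zeta^N_N:=B_N+i,\qquad \zeta^N_k:=B_k-1/\zeta^N_{k+1}\quad(0\le k<N).
\]
These numbers have positive imaginary part. Let $K(\zeta,y):=\im\zeta/(\pi|y-\zeta|^2)$ be the Cauchy density with parameter $\zeta$, and define the probability densities
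\begin{equation}\label{pdef}
p^N_k(y):=\E K(\zeta^N_k,y).
\end{equation}
For a function $g$, set $\cI g(x):=x^{-2}g(1/x)$ if $x\ne0$, and $\cI g(0):=0$. A direct computation gives $K(b-1/\zeta,y)=x^{-2}K(\zeta,1/x)$ whenever $x=b-y\neq0$. Hence, for every $y\in\R$,
\begin{equation}\label{prec}
p^N_k(y)\ge\E\big[\cI p^N_{k+1}(B_k-y)\big].
\end{equation}
We write $p^N_k(y;\lambda)$ for \eqref{pdef} computed under the conditional law of $(\lambda-V_k(\lambda))_{k\ge 0}$ given $\cS$.

\begin{lemma}\label{approx}
As measures on $\R$, $\mu(d\lambda)\ge\E\big[\liminf_{N\to\infty}p^N_0(0;\lambda)\big]\,d\lambda$.
\end{lemma}

\begin{proof}
Let $\cT_N$ be the finite tree containing $o$ that remains when the edge $\{v_N,v_{N+1}\}$ is deleted. Let $A_N$ be its adjacency matrix with an independent standard Cauchy variable $W$ added to the diagonal entry at $v_N$. Let $\sigma_N$ be the spectral measure of $A_N$ at $o$. If $\psi$ has finite support, then $A_N\psi=A\psi$ for all large $N$. Such vectors form a core for $A$, so $A_N\to A$ in the strong resolvent sense \cite[Theorem VIII.25]{RS}. Thus $\E\sigma_N\to\mu$ weakly.

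The Stieltjes transform of $\sigma_N$ is $1/Y_0$, where
\[
Y_N=z-V_N(z)-W,\qquad Y_k=z-V_k(z)-1/Y_{k+1}.
\]
For $\im z>0$, this is a bounded analytic function of $W$ on $\{\im W\le0\}$, because $\im Y_k\ge\im z$ there. By the Poisson formula, averaging over $W$ amounts to setting $W=-i$. Letting $z\to\lambda$, we see that the average of $\sigma_N$ over $W$ dominates $-\pi^{-1}\im(1/\zeta_0^N)\,d\lambda=K(\zeta^N_0,0)\,d\lambda$. Therefore $\E\sigma_N\ge\E[p_0^N(0;\lambda)]\,d\lambda$. Integrate a non-negative bounded continuous function against both sides and apply Fatou's lemma.
\end{proof}

\section{The distributions of the potentials along the ray}\label{spot}

Let $\tau_j$ be the star whose root has $j\ge0$ children. Its Green function at the root is
\[
x_j:=\frac{\lambda}{\lambda^2-j}.
\]
Clearly $\Prob(\cF_s=\tau_j)>0$ for all $s>0$. Put $\omega_j:=\int_0^1e^{-\beta s}\,\Prob(\cF_s=\tau_j)\,ds>0$. For a vertex with lifetime $t\ge1$ and strength $Z$, consider the type R children with lifetime below $1$ and subtree $\tau_j$. Their numbers, for $j\ge0$, are Poisson with means $Ze^{\beta t}\omega_j$, and are independent of each other and of the remaining children.

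Write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and recall that $1-\cos2\pi x\ge8\|x\|^2$. The next three lemmas are proved in Section \ref{ssup}. The first says that the numbers $x_j$ are far from every lattice.

\begin{lemma}\label{dioph}
For almost every $\lambda$ and all integers $d,h\ge1$, there is $c>0$ such that
\[
\max_{0\le j\le h}\|\theta x_j^d\|\ge c\min\{|\theta|,|\theta|^{-2/h}\}\quad\text{for all real }\theta\ne0.
\]
\end{lemma}

This suffices for preferential attachment, where $v_k$ has exponentially many stars of each shape as children. In the random recursive tree their expected number is bounded. We then use stars among the grandchildren of $v_k$, which requires two more estimates.

\begin{lemma}\label{diff}
For almost every $\lambda$ and every integer $D\ge2$, there are $c,y_0>0$ such that for all real $y,\xi$ with $|y|\ge y_0$ and $|y|^2\le|\xi|\le|y|^D$,
\[
\max_{0\le j\le32,\ 0\le\ell\le D}\Big\|\frac{\xi}{y-\ell x_j}\Big\|\ge c|y|^{-1/16}.
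\]
\end{lemma}

\begin{lemma}\label{size}
For the random recursive tree, let $1/Q_s$ be the Green function of $\cF_s$ at its root, evaluated at $\lambda$. For almost every $\lambda$ and all sufficiently large integers $u$,
\[
\int_0^u\Prob\big(u^{1/5}<|Q_s|\le u^4\big)\,ds\ge u/5.
\]
\end{lemma}

We can now state the properties of $(B_k)$ that we need. Let $n_k:=e^{2k/\gamma}$ for the preferential attachment tree, and $n_k:=k^{10}$ for the random recursive tree.

\begin{prop}\label{cond}
For almost every $\lambda$, the conditional law of $(B_k)$ given $\cS$ almost surely has the following properties.
\begin{enumerate}
\item[(A)] $\sum_k\Prob(|B_k|>n_k)<\infty$.
\item[(B)] For every $\alpha\ge1$ and all sufficiently large $k$, we have $|\E e^{i\eta B_k}|\le n_k^{-\alpha}$ whenever $n_k\le|\eta|\le n_k^\alpha$.
\item[(C)] Each $B_k$ has an atom, and the atoms of $B_0$ are dense in $\R$.
\end{enumerate}
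\end{prop}

\begin{proof}
Almost surely $t_k/k\to1/\gamma$ and $\log Z_k=o(k)$. We fix such a realisation and work conditionally on $\cS$. By Fubini's theorem, it is enough to prove the claims for almost every $\lambda$.

\emph{Property (A).} The function $V_k$ is the Stieltjes transform of a measure whose mass is the number $d_k$ of type R children of $v_k$. For preferential attachment $\E d_k=Z_k(e^{t_k}-1)=n_k^{1/2+o(1)}$, and for the recursive tree $\E d_k=t_k$. In both cases \eqref{weak} gives
\[
\int_\R\sum_{k\ge1}\Prob(|V_k(\lambda)|>n_k/2)\,d\lambda\le2C_0\sum_{k\ge1}\E d_k/n_k<\infty,
\]
which implies (A) for almost every $\lambda$.

\emph{Property (C).} The $B_k$ are discrete. Choose $j>\lambda^2$. Then $x_0$ and $x_j$ have opposite signs and an irrational ratio, so $\{\lambda-\ell x_0-\ell'x_j:\ell,\ell'\in\mathbb Z_{\ge0}\}$ is dense. Each point of this set is an atom of $B_0$.

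\emph{Property (B) for preferential attachment.} Let $h=\lceil24\alpha\rceil$ and $n_k\le|\eta|\le n_k^\alpha$. Since $V_k(\lambda)$ is compound Poisson, for large $k$ we have
\[
-\log|\E e^{i\eta B_k}|\ge Z_ke^{t_k}\sum_{j=0}^h\omega_j(1-\cos\eta x_j)\ge c\,n_k^{1/3}|\eta|^{-4/h}\ge c\,n_k^{1/6},
\]
where we used Lemma \ref{dioph} with $d=1$. This proves (B).

\emph{Property (B) for the recursive tree.} Let $u=\lfloor t_k\rfloor$, so that $k/2\le u\le2k$ for large $k$. We have
\begin{equation}\label{levy}
-\log|\E e^{i\eta B_k}|\ge\int_1^u\E[1-\cos(\eta/Q_s)]\,ds.
\end{equation}
For $s\ge1$, write $Q_s=Q'_s-X$ with $X=\sum_{j=0}^{32}P_jx_j$. Here $P_j$ counts the children of the root of $\cF_s$ with lifetime below $1$ and subtree $\tau_j$. The variable $X$ is independent of $Q'_s$, and its law does not depend on $s$. So Lemma \ref{size} gives, for large $k$,
\begin{equation}\label{Qprime}
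\int_1^u\Prob\big(u^{1/5}/2\le|Q'_s|\le2u^4\big)\,ds\ge u/6.
\end{equation}
Suppose that $u^{1/5}/2\le|y|\le2u^4$ and $n_k\le|\eta|\le n_k^\alpha$. With $D=\lceil60\alpha\rceil$, we have $|y|^2\le|\eta|/2\pi\le|y|^D$ for large $k$. The variable $X$ takes each of the finitely many values $\ell x_j$, $j\le32$, $\ell\le D$, with positive probability. By Lemma \ref{diff},
\[
\E\big[1-\cos(\eta/(y-X))\big]\ge c|y|^{-1/8}\ge c\,u^{-1/2}.
\]
Together with \eqref{Qprime}, this shows that \eqref{levy} is at least $c\sqrt k$, and (B) follows.
\end{proof}

\section{Proof of the main results: the tree case}\label{stree}

The following proposition makes no reference to trees.

\begin{prop}\label{smooth}
Let $(n_k)_{k\ge1}$ be positive numbers with $\sum_k1/n_k<\infty$ and $n_{k+1}\le n_k^2$ for all large $k$. Let $(B_k)_{k\ge0}$ be independent real variables satisfying (A), (B) and (C). Then $\liminf_{N\to\infty}p_0^N(0)>0$.
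\end{prop}

\begin{proof}
Let $\mathcal C_k$ be the set of functions $f\ge0$ that have Lipschitz constant at most $n_k^3$ and vanish outside $\{n_k^{-2}\le|y|\le n_k^5\}$. For large $k$, fix a function $\chi_k:\R\to[0,1]$ with Lipschitz constant at most $n_k^2$, which vanishes outside that set and equals one on $\{2n_k^{-2}\le|y|\le2n_k^4\}$. Put
\[
\varepsilon_k:=\Prob(|B_k|>n_k)+5/n_k,
\]
which is summable. We claim that there is $k_0$ such that for all $N\ge k\ge k_0$,
\begin{equation}\label{claim}
\text{there is }f\in\mathcal C_k\text{ with }f\le p_k^N\text{ everywhere and }\int f\ge1-\sum_{j=k}^N\varepsilon_j.
\end{equation}
We argue by downward induction on $k$. All requirements that $k$ be large are independent of $N$.

\emph{Step 1: the base case.} The function $p_N^N$ is the density of $B_N+W$, with $W$ an independent standard Cauchy variable. It is bounded by one and has Lipschitz constant at most one. So $f=\chi_Np^N_N$ belongs to $\mathcal C_N$, and
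\[
1-\int f\le4n_N^{-2}+\Prob(|B_N|>n_N)+\Prob(|W|>n_N^4)\le\varepsilon_N.
\]

\emph{Step 2: inversion.} Suppose that $g\in\mathcal C_{k+1}$ satisfies \eqref{claim} at level $k+1$, and write $n=n_k$. Then $g$ vanishes outside $\{n^{-4}\le|y|\le n^{10}\}$ and has Lipschitz constant at most $n^6$, so $g\le n^{16}$. It follows that $\cI g$ is supported in $[-n^4,n^4]$ and that $\int\cI g=\int g\le1$. From
\[
(\cI g)'(x)=-2x^{-3}g(1/x)-x^{-4}g'(1/x),
\]
we see that $\cI g$ has Lipschitz constant at most $n^{47}$. Define $H(y):=\E[\cI g(B_k-y)]$. By \eqref{prec}, $0\le H\le p_k^N$. Moreover, $H$ has Lipschitz constant at most $n^{47}$, and
\begin{equation}\label{Hprop}
\int H=\int g,\qquad\int_{|y|>2n^4}H\le\Prob(|B_k|>n),\qquad|\widehat H(\eta)|\le|\E e^{i\eta B_k}|,
\end{equation}
where $\widehat H(\eta)=\int e^{i\eta y}H(y)\,dy$.

\emph{Step 3: smoothing.} Let $\phi$ be the probability density proportional to $(\sin(y/4)/y)^4$. It has a finite first absolute moment, and $\widehat\phi$ vanishes outside $[-1,1]$. Put $\Omega=n^{55}$ and $\phi_\Omega(y)=\Omega\phi(\Omega y)$. The Lipschitz bound on $H$ gives $\|H-H*\phi_\Omega\|_\infty\le Cn^{-8}$. Define the real function
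\[
L(y):=\frac1{2\pi}\int_{-n}^ne^{-i\eta y}\widehat H(\eta)\widehat\phi(\eta/\Omega)\,d\eta.
\]
By Fourier inversion, \eqref{Hprop} and (B) with $\alpha=63$, we have $\|H*\phi_\Omega-L\|_\infty\le\Omega n^{-63}=n^{-8}$. Thus, for large $k$,
\[
\|H-L\|_\infty\le n^{-7},\qquad\|L\|_\infty\le n/\pi,\qquad\|L'\|_\infty\le n^2/2\pi.
\]
Set $f:=\chi_k\max\{L-n^{-7},0\}$. Then $f\in\mathcal C_k$ and $f\le H\le p_k^N$. Also $H\le n$ everywhere, and $f\ge H-2n^{-7}$ wherever $\chi_k=1$. Using \eqref{Hprop},
\[
\int f\ge\int g-\Prob(|B_k|>n)-4n^{-2}\cdot n-4n^4\cdot2n^{-7}\ge\int g-\varepsilon_k.
\]
This proves \eqref{claim}.

\emph{Step 4: reaching the root.} Increase $k_0$ so that $\sum_{j\ge k_0}\varepsilon_j\le1/2$, and take a subsequence of $N$ along which $p_0^N(0)$ tends to its lower limit. By the Arzel\`a--Ascoli theorem, along a further subsequence the functions given by \eqref{claim} for $k=k_0$ converge uniformly to a continuous function with integral at least $1/2$. Hence there are $c>0$ and a non-empty open interval $J$ such that $p^N_{k_0}\ge c\mathbf 1_J$ for all large $N$ in this subsequence.

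If $p_{k+1}^N\ge c\mathbf 1_J$, then $\cI p_{k+1}^N\ge c'\mathbf 1_{J'}$, where $c'>0$ and the non-empty open interval $J'$ depend only on $c$ and $J$. For any atom $b$ of $B_k$, \eqref{prec} then gives
\[
p_k^N\ge c'\,\Prob(B_k=b)\,\mathbf 1_{b-J'}.
\]
Apply this for $k=k_0-1,\dots,0$. At the last step, (C) allows us to choose $b\in J'$, so that $0\in b-J'$. We obtain a positive lower bound on $p_0^N(0)$ along the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
By Propositions \ref{cond} and \ref{smooth}, for almost every $\lambda$ we have $\liminf_Np_0^N(0;\lambda)>0$ almost surely. The theorem follows from Lemma \ref{approx}.
\end{proof}

\section{Proof of the main results: the multi-edge case}\label{sgraph}

Let $m\ge2$, so that $\beta=1$ and $\gamma=1+\delta/m$. Now every subtree of $\cT$ is infinite, and we work with boundary values. By Fubini's theorem, for almost every $\lambda$, almost surely all $\Gamma_v(\lambda)$ exist, are finite and non-zero, and satisfy \eqref{rec}. The following criterion is proved in Section \ref{ssup}.

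\begin{lemma}\label{tail}
Let $f$ be the density of the absolutely continuous part of $\mu$. For almost every $\lambda$,
\[
f(\lambda)\ge\frac1\pi\E|\im\Gamma_o(\lambda)|\quad\text{and}\quad f(\lambda)\ge\frac1{2C_0}\liminf_{r\downarrow0}\frac1r\,\Prob\big(|1/\Gamma_o(\lambda)|<r\big).
\]
\end{lemma}

It therefore suffices to consider those $\lambda$ for which $\Gamma_o(\lambda)$ is almost surely real. For such $\lambda$, all $\Gamma_v(\lambda)$ are almost surely real, by \eqref{rec} and the fact that their imaginary parts have the same sign.

We next find a Galton--Watson process inside $\cT$. Fix $w>0$, and let $\vartheta$ be the law with density $e^{-s}/(1-e^{-w})$ on $(0,w)$. Let $\cU$ be the subtree of a type R vertex whose lifetime has law $\vartheta$. The Poisson intensity in Definition \ref{ppt} has product form. So if a vertex has lifetime $t\ge w$ and strength $Z$, then its type R children with lifetime below $w$ carry a Poisson number of independent copies of $\cU$, with mean $Ze^t(1-e^{-w})$. In particular, the almost sure statements above also hold in $\cU$.

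Let $v$ be a type R vertex with lifetime below $w$. Consider its type L children with lifetime at least $w$, and call their type R children with lifetime below $w$ the \emph{successors} of $v$. Starting from the root of $\cU$, the successors form a Galton--Watson process. If $E$ is exponential with rate $\gamma$, the mean number of offspring is
\[
(m-1)(m+\delta+1)\int_0^w\E\big[e^E;\,E\ge w-s\big]\,ds.
\]
As $w\to\infty$, this increases to $(m-1)(m+\delta+1)\E[Ee^E]$. The limit is infinite if $\delta\le0$. If $\delta>0$, it equals $(m-1)(m+\delta+1)m(m+\delta)/\delta^2>2$. We fix $w$ so that the process is supercritical.

Call a type R vertex with lifetime below $w$ \emph{fertile} if its process of successors survives. This has positive probability whatever the lifetime. Let $\nu$ be the law of $\Gamma(\lambda)$ at the root of $\cU$, given that the root is fertile.

\begin{lemma}\label{conv}
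For almost every $\lambda$ such that $\Gamma_o(\lambda)$ is almost surely real, the following holds. For every $y\in\R$ there is $N$ such that $\nu^{*N}$ dominates a measure with a continuous density that is positive at $y$.
\end{lemma}

We use the following special case of \cite[Theorem 1.5]{Li}. Let $g$ be a random element of $\mathrm{SL}_2(\R)$ with $\E\|g\|_{\mathrm{op}}^s<\infty$ for some $s>0$, and suppose that the support of its law generates a Zariski dense subgroup. Let $\nu$ be a stationary probability measure for the M\"obius action of $g$ on $\R\cup\{\infty\}$. Then there is $\epsilon>0$ such that for every smooth compactly supported $\varphi:\R\to[0,1]$,
\begin{equation}\label{li}
\Big|\int e^{i\eta x}\varphi(x)\,\nu(dx)\Big|=O(|\eta|^{-\epsilon})\quad\text{as }|\eta|\to\infty.
\end{equation}

\begin{proof}[Proof of Lemma \ref{conv}]
Condition the root $v$ of $\cU$ to be fertile. Choose a fertile successor $v''$ uniformly at random, and let $v'$ be its parent. The subtree of $v''$ is a fertile copy of $\cU$, independent of the rest of the tree. By \eqref{rec},
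\begin{equation}\label{stat}
\Gamma_v=\frac{1}{a_1-\dfrac{1}{a_2-\Gamma_{v''}}},
\end{equation}
where $\lambda-a_1$ and $\lambda-a_2$ are the sums of $\Gamma(\lambda)$ over the other children of $v$ and of $v'$, respectively. Thus $\nu$ is stationary for $g=M(a_1)M(a_2)$, where
\[
M(a):=\begin{pmatrix}0&1\\-1&a\end{pmatrix}.
\]

\emph{Moments.} Let $\Delta$ be the total number of children of $v$ and of its type L children. Given their lifetimes and strengths, $\Delta$ has mean at most $m^2+e^w(Z+\sum_{i<m}Z_ie^{E_i})$, where the $E_i$ are exponential with rate $\gamma$. Hence $\E\Delta^s<\infty$ for $0<s<\min\{1,\gamma\}$, and this remains true after conditioning on fertility. Each $\lambda-a_i$ is the Stieltjes transform of a measure of mass at most $\Delta$. By \eqref{weak}, $\int_I|\lambda-a_i|^s\,d\lambda\le C\Delta^s$ for every bounded interval $I$. So for almost every $\lambda$ we have $\E|a_i|^s<\infty$, and therefore $\E\|g\|_{\mathrm{op}}^{s/2}<\infty$.

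\emph{Support.} Let $S_1$ be the sum of $\Gamma(\lambda)$ over the fertile type R children of $v$. Let $S_2$ be the sum over the type R children of $v'$ with lifetime at least $w$. These children play no part in the conditioning or in the choice of $v''$. Given everything else, $S_1$ and $S_2$ are therefore independent compound Poisson variables. Their jump measures are non-zero and do not charge $0$, and that of $S_1$ is absolutely continuous with respect to $\nu$. Consequently there are real numbers $b_1,b_2$ and non-zero $y_1,y_2$, with $y_1\in\supp\nu$, such that the support of $(a_1,a_2)$ contains
\[
\{(b_1-iy_1,\ b_2-jy_2):i,j\in\mathbb Z_{\ge0}\}.
\]
This set is Zariski dense in $\R^2$. So the Zariski closure of the group generated by the support of $g$ contains $M(a)M(b)$ for all real $a,b$. It then contains
\[
M(a)M(a')^{-1}=\begin{pmatrix}1&0\\a-a'&1\end{pmatrix}\quad\text{and}\quad M(b')^{-1}M(b)=\begin{pmatrix}1&b'-b\\0&1\end{pmatrix},
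\]
and these matrices generate $\mathrm{SL}_2(\R)$. Hence \eqref{li} holds.

Next, fix $x\in\supp\nu$ and $j$ with $b_2-jy_2\ne x$. By \eqref{stat}, $\supp\nu$ contains $(b_1-iy_1-(b_2-jy_2-x)^{-1})^{-1}$ for all large $i$, and this number eventually has the opposite sign to $y_1$. So $\supp\nu$ contains points $y_+>0>y_-$.

\emph{Convolution.} Choose $\varphi$ with $\int\varphi\,d\nu>0$, and an integer $N_0>1/\epsilon$. By \eqref{li}, $(\varphi\nu)^{*N_0}$ has a bounded continuous density $p$, which is positive on some open interval $J$. Then $p^{*j}$ is bounded, continuous and positive on $jJ$. Take $j$ so large that $jJ$ is longer than $y_+-y_-$. There are integers $i_+,i_-\ge0$ with $y-i_+y_+-i_-y_-\in jJ$. The function $p^{*j}*\nu^{*(i_++i_-)}$ is continuous and positive at $y$, and it is the density of a measure dominated by $\nu^{*(jN_0+i_++i_-)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
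By Lemma \ref{tail}, we may assume that $\Gamma_o(\lambda)$ is almost surely real and that Lemma \ref{conv} applies. With positive probability, the lifetime of $o$ exceeds $w$. On this event, \eqref{rec} gives
\[
1/\Gamma_o(\lambda)=B-\sum_{i=1}^P\Gamma_i,
\]
where the sum is over the fertile type R children of $o$ with lifetime below $w$. Given $B$ and the lifetime and strength of $o$, the variable $P$ is Poisson with positive mean and the $\Gamma_i$ are i.i.d.\ with law $\nu$. By Lemma \ref{conv} with $y=B$, the conditional probability that $|1/\Gamma_o(\lambda)|<r$ is at least $cr$ for small $r$, where $c>0$ depends on the conditioning. Fatou's lemma shows that the lower limit in Lemma \ref{tail} is positive.
\end{proof}

\section{Supplementary proofs}\label{ssup}

\subsection{Proofs of Lemmas \ref{dioph} and \ref{diff}}

We use the following consequence of \cite[Theorem A]{KM}. Let $f_1,\dots,f_h$ be real analytic on an open interval, with $1,f_1,\dots,f_h$ linearly independent over $\R$. Then for almost every $\lambda$ in the interval, only finitely many integers $q\ge1$ satisfy $\max_j\|qf_j(\lambda)\|\le q^{-2/h}$.

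\begin{proof}[Proof of Lemma \ref{dioph}]
Let $f_j:=(x_j/x_0)^d=(\lambda^2/(\lambda^2-j))^d$ for $1\le j\le h$. These rational functions have distinct poles, so $1,f_1,\dots,f_h$ are linearly independent on every interval. Also $f_1(\lambda)$ is irrational for transcendental $\lambda$. Hence for almost every $\lambda$ there is $c>0$ such that $\max_j\|qf_j\|\ge c|q|^{-2/h}$ for all integers $q\ne0$.

Let $\Lambda:=\max_{0\le j\le h}\|\theta x_j^d\|$, and let $q$ be an integer nearest to $\theta x_0^d$. If $q=0$, then $\Lambda\ge|\theta x_0^d|$. Otherwise $|q|\le2|\theta x_0^d|$ and
\[
\|qf_j\|\le\|\theta x_j^d\|+|f_j|\,|q-\theta x_0^d|\le(1+|f_j|)\Lambda,
\]
so $\Lambda\ge c|\theta|^{-2/h}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{diff}]
There is an integer $1\le d\le D$ such that
\[
|y|^{-1/16}\le|\xi|\,|y|^{-d-1}<|y|^{15/16}.
\]
Put $\theta:=d!\,\xi y^{-d-1}$ and $b:=\min\{|\theta|,|\theta|^{-1/16}\}$. Then $b\ge c|y|^{-1/16}$, and $|\theta|/b=\max\{1,|\theta|^{17/16}\}\le C|y|^{255/256}$. For $j\le32$, taking a finite difference of order $d$ gives
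\[
\sum_{\ell=0}^d(-1)^{d-\ell}\binom d\ell\frac{\xi}{y-\ell x_j}=\frac{d!\,\xi x_j^d}{\prod_{\ell=0}^d(y-\ell x_j)}=\theta x_j^d+O(|\theta|/|y|).
\]
The error term is $O(b|y|^{-1/256})$. By Lemma \ref{dioph} with $h=32$, if $|y|$ is large then for some $j\le32$ the left-hand side is at distance at least $cb$ from $\mathbb Z$. That distance is at most $2^d\max_{\ell\le d}\|\xi/(y-\ell x_j)\|$, which proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{size}}

\begin{proof}
We first record a standard concentration bound. Let $V$ be compound Poisson, with a jump measure that gives mass at least $M$ to $\{|x|\ge a\}$. Esseen's inequality \cite[Chapter III]{Petrov} and Jensen's inequality give
\begin{equation}\label{conc}
\begin{split}
\sup_b\Prob(|V-b|\le a)&\le Ca\int_{-1/a}^{1/a}|\E e^{i\eta V}|\,d\eta\\
&\le C\sup_{|x|\ge a}a\int_{-1/a}^{1/a}e^{-M(1-\cos\eta x)}\,d\eta\le\frac{C}{\sqrt M}.
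\end{split}
\end{equation}
By \eqref{rec}, $\lambda-Q_s$ is compound Poisson with jump measure $\int_0^s\Prob(1/Q_{s'}\in\cdot)\,ds'$. Let $r=u^{1/5}$. We claim that for large $u$,
\begin{equation}\label{low}
\int_0^u\Prob(|Q_s|>r)\,ds\ge u/4.
\end{equation}
This is clear if the integral over $(0,u/2)$ is at least $u/4$. Otherwise, for every $s\ge u/2$ the jump measure of $\lambda-Q_s$ gives mass at least $u/4$ to $\{|x|\ge1/r\}$. Cover $[-r,r]$ by $O(r^2)$ intervals of length $2/r$ and apply \eqref{conc}. This gives $\Prob(|Q_s|\le r)\le Cr^2u^{-1/2}\le1/2$ for $s\ge u/2$, and \eqref{low} follows.

Finally, the root of $\cF_s$ has $s$ children on average, so \eqref{weak} yields
\[
\int_\R\int_0^u\Prob(|\lambda-Q_s|>u^4/2)\,ds\,d\lambda\le C_0u^{-2}.
\]
The right-hand side is summable over integers $u$. Thus for almost every $\lambda$, $\int_0^u\Prob(|Q_s|>u^4)\,ds\to0$ along the integers. Subtracting this from \eqref{low} completes the proof.
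\end{proof}

\subsection{Proof of Lemma \ref{tail}}

\begin{proof}
The first bound follows by taking expectations in $\sigma\ge\pi^{-1}|\im\Gamma_o(\lambda)|\,d\lambda$. For the second, let $I$ be a compact interval inside an open interval $J$, and let $d$ be the distance from $I$ to $J^c$. On $I$, the Stieltjes transform of the restriction of $\sigma$ to $J^c$ has modulus at most $1/d$. Applying \eqref{weak} to the restriction of $\sigma$ to $J$, we obtain for $r<d/2$,
\[
\mathrm{Leb}\{\lambda\in I:|\Gamma_o(\lambda)|>1/r\}\le2C_0\,r\,\sigma(J).
\]
Take expectations, use Fatou's lemma, and let $J$ shrink to $I$. This gives
\[
\int_I\liminf_{r\downarrow0}\frac1r\,\Prob\big(|1/\Gamma_o(\lambda)|<r\big)\,d\lambda\le2C_0\,\mu(I).
\]
The claim follows from the Lebesgue differentiation theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AP} J. Angst and G. Poly. A weak Cram\'er condition and application to Edgeworth expansions. \emph{Electron. J. Probab.} 22 (2017).
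\bibitem{AB} A. Arras and C. Bordenave. Existence of absolutely continuous spectrum for Galton--Watson random trees. \emph{Comm. Math. Phys.} 403 (2023).
\bibitem{BA} A.-L. Barab\'asi and R. Albert. Emergence of scaling in random networks. \emph{Science} 286 (1999).
\bibitem{BBCS} N. Berger, C. Borgs, J. T. Chayes and A. Saberi. Asymptotic behavior and distributional limits of preferential attachment graphs. \emph{Ann. Probab.} 42 (2014).
\bibitem{BES} S. Bhamidi, S. N. Evans and A. Sen. Spectra of large random trees. \emph{J. Theoret. Probab.} 25 (2012). arXiv:0903.3589.
\bibitem{Bob} S. G. Bobkov. Central limit theorem and Diophantine approximations. \emph{J. Theoret. Probab.} 31 (2018).
\bibitem{Bor} C. Bordenave. \emph{Spectrum of random graphs}. Lecture notes, 2016.
\bibitem{BSV} C. Bordenave, A. Sen and B. Vir\'ag. Mean quantum percolation. \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem{BD} J. Bourgain and S. Dyatlov. Fourier dimension and spectral gaps for hyperbolic surfaces. \emph{Geom. Funct. Anal.} 27 (2017).
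\bibitem{Car} R. Carmona. One-dimensional Schr\"odinger operators with random or deterministic potentials: new spectral types. \emph{J. Funct. Anal.} 51 (1983).
\bibitem{FDBV} I. J. Farkas, I. Der\'enyi, A.-L. Barab\'asi and T. Vicsek. Spectra of ``real-world'' graphs: beyond the semicircle law. \emph{Phys. Rev. E} 64 (2001).
\bibitem{vdH} R. van der Hofstad. \emph{Random Graphs and Complex Networks}, Volume 2. Cambridge University Press, 2024.
\bibitem{Imb} J. Z. Imbrie. Localization and eigenvalue statistics for the lattice Schr\"odinger operator with discrete disorder. \emph{Rev. Math. Phys.} 33 (2021).
\bibitem{Keller} M. Keller. Absolutely continuous spectrum for multi-type Galton Watson trees. \emph{Ann. Henri Poincar\'e} 13 (2012).
\bibitem{Kha} M. Kharouf. Limiting empirical spectral measure of the normalized Laplacian in preferential attachment graphs. arXiv:2603.04076 (2026).
\bibitem{KM} D. Y. Kleinbock and G. A. Margulis. Flows on homogeneous spaces and Diophantine approximation on manifolds. \emph{Ann. of Math.} 148 (1998).
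\bibitem{Li} J. Li. Fourier decay, renewal theorem and spectral gaps for random walks on split semisimple Lie groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022). arXiv:1811.06484.
\bibitem{Liu} Q. Liu. Asymptotic properties and absolute continuity of laws stable by random weighted mean. \emph{Stochastic Process. Appl.} 95 (2001).
\bibitem{Lo} T. Y. Y. Lo. Weak local limit of preferential attachment random trees with additive fitness. arXiv preprint, March 2021.
\bibitem{Loomis} L. H. Loomis. A note on the Hilbert transform. \emph{Bull. Amer. Math. Soc.} 52 (1946).
\bibitem{MV} D. Montealegre and V. Vu. Spectrum of complex networks. arXiv:1809.05469 (2018).
\bibitem{Petrov} V. V. Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.
\bibitem{Pol} A. Poltoratski. On the distributions of boundary values of Cauchy integrals. \emph{Proc. Amer. Math. Soc.} 124 (1996).
\bibitem{RS} M. Reed and B. Simon. \emph{Methods of Modern Mathematical Physics I: Functional Analysis}. Academic Press, 1980.
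\bibitem{Salez} J. Salez. Spectral atoms of unimodular random trees. \emph{J. Eur. Math. Soc.} 22 (2020).
\end{thebibliography}

\end{document}
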